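\documentclass[aps,pre,onecolumn,eqsecnum]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Imm}{\operatorname{Im}}
\newcommand{\DD}{\mathcal D}

\begin{document}
\title{Ring dark solitary waves: arbitrary input versus adiabatic theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The adiabatic law of Kivshar and Yang describes a dark ring that already has the shape of a soliton. Holograms and masks do not produce such rings. For the radial defocusing cubic Schr\"odinger equation we prove that the law holds for a ring-shaped input of any profile and of large radius $R$. Each Zakharov--Shabat eigenvalue of the profile generates exactly one soliton ring. Over propagation distances of order $R$, its radius follows the adiabatic law with a relative error $O(R^{-1/2})$, through the black turning point, through collisions with other rings, and in the presence of radiation that need not be small. A monotonic phase step $\Delta\Phi$ with $0<|\Delta\Phi|\le\pi$ generates only expanding rings for one sign of $\Delta\Phi$. For the other sign all rings first contract, to radii below the sharp bound $R\sin^3(|\Delta\Phi|/2)$. The proof rests on an exact monotonicity identity for the eigenfunctions.
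\end{abstract}

\maketitle

\section{Introduction}

In one transverse dimension the defocusing nonlinear Schr\"odinger equation (NLSE) is integrable, and the dark solitons contained in a beam are given by the eigenvalues of the Zakharov--Shabat (ZS) operator \cite{ZS}. Bending a dark stripe into a ring destroys the integrability. The eigenvalues are no longer conserved, the contrast changes with the radius, and the radiation that runs inward is focused on the axis and returns to the ring.

Ring dark solitary waves (RDSWs) go back to Kivshar and Yang \cite{KY}. Assuming a soliton profile with slowly varying parameters, they found that a ring either expands from the start, or contracts until it is black and then expands. Frantzeskakis and Malomed \cite{FM} derived long-wave equations for shallow rings, and Theocharis \emph{et al.}\ \cite{Theo} studied rings in condensates. Kamchatnov and Korneev \cite{KK} obtained the adiabatic law from energy conservation and extended it to general nonlinearities. These derivations are formal, as are the perturbation theories that include the shelf emitted by a dark soliton \cite{ANHF,OPY}.

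Dreischuh \emph{et al.}\ \cite{exp} observed both types of motion, using holograms with circular phase jumps of either sign. The agreement with Ref.~\cite{KY} was qualitative. They also stressed that ideal initial conditions are hardly attainable, and they observed a ring splitting in two. A theory that starts from one soliton cannot say which rings a given mask produces, or whether they obey the adiabatic law when a finite fraction of the input energy is radiation.

The closest rigorous results concern other settings. For the unperturbed planar NLSE, single solitons are asymptotically stable \cite{BGS,GS,HZ}, and localized data resolve into solitons \cite{CJ}. The cylindrical Korteweg--de Vries approximation has been justified for small waves of a Boussinesq equation \cite{HPS}. Recently, Holmer and Malik \cite{HM} proved an adiabatic law for a planar grey soliton in a slowly varying field coupled to the momentum. Their data are close to one soliton, which must stay away from the black state.

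Here we prove the Kivshar--Yang law in a Kerr medium with no assumption that the input is close to a soliton or to a sum of solitons. Section~\ref{s2} states the results, and Secs.~\ref{s3} and \ref{s4} contain the proofs. In Sec.~\ref{s5} we derive the sign rule observed in Ref.~\cite{exp} and express the minimum radius through the encoded phase shift.

\section{RDSW radius and contrast vs.\ input profile}
\label{s2}

We consider radial solutions of
\begin{equation}
iu_z+u_{rr}+\frac1r u_r+2(1-|u|^2)u=0
\label{nls}
\end{equation}
with finite energy $E=\int_0^\infty[|u_r|^2+(1-|u|^2)^2]\,r\,dr$ and with $\Delta u\in L^2(\mathbb R^2)$ at $z=0$. They exist for all $z$ and conserve $E$, and $u_z$ and $\Delta u$ are continuous in $z$ with values in $L^2$ \cite{Gerard}. None of our constants depends on the size of $\Delta u$.

The planar equation
\begin{equation}
U_z=iU_{xx}+2i(1-|U|^2)U
\label{planar}
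\end{equation}
has the energy $H[U]=\int e\,dx$, where $e=|U_x|^2+(1-|U|^2)^2$. Its dark solitons are $S_\lambda(x-2\lambda z)$, with
\[
S_\lambda(x)=\nu\tanh\nu x+i\lambda,\qquad \nu=\sqrt{1-\lambda^2},\qquad |\lambda|<1 .
\]
The contrast is $\nu^2$. The ZS operator is
\[
L_U=-i\sigma_3\partial_x+Q(U),\qquad
Q(U)=\begin{pmatrix}0&-iU\\ i\bar U&0\end{pmatrix},\qquad \sigma_3={\rm diag}(1,-1).
\]
By an eigenvalue we always mean one in the gap $(-1,1)$.

In the variables $s=r/R$ and $\tau=z/R$ the adiabatic law \cite{KY} is
\begin{equation}
\frac{ds}{d\tau}=2\lambda,\qquad \frac{d\lambda}{d\tau}=\frac{2\nu^2}{3s}.
\label{KY}
\end{equation}
Since $s\nu^3$ is conserved and $|ds/d\tau|\le2$, it defines a complete flow $\mathcal K_\tau$ on $\Omega=(0,\infty)\times(-1,1)$. Its generator is $\mathcal X=2\lambda\partial_s+(2\nu^2/3s)\partial_\lambda$.

A family of inputs, indexed by $R$, is called \emph{ring-shaped with profile $f$} if $H[f]<\infty$, $E=O(R)$, and
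\begin{equation}
\sup_{r\ge aR}|u(r,0)-f(r-R)|=O(R^{-1/2})\qquad\text{for every }a>0 .
\label{input}
\end{equation}
An example is $u(r,0)=f(r-R)$, where $f$ is any smooth function that equals constants of modulus one on the two sides of a bounded interval. Let $\lambda_k^0$ be the eigenvalues of $L_f$, and put
\[
(s_k(\tau),\lambda_k(\tau))=\mathcal K_\tau(1,\lambda_k^0).
\]

\medskip\noindent
\textbf{Theorem 1.} \emph{For a ring-shaped input and any fixed $\tau_*>0$ the following hold.}

i) \emph{Each eigenvalue generates a ring. For every $k$ and $\ell>0$ there is a constant $C$ such that, for all large $R$, there are functions $X_k(z)$ and $\gamma_k(z)$ on $[0,\tau_*R]$ with}
\begin{gather}
|X_k(z)-Rs_k(z/R)|\le CR^{1/2},\label{radius}\\
\int_0^{\tau_*R}\max_{|y|\le\ell}\big|u(X_k(z)+y,z)-e^{i\gamma_k(z)}S_{\lambda_k(z/R)}(y)\big|^2dz\le C .\label{shape}
\end{gather}

ii) \emph{There are no other soliton rings of radius comparable to $R$. Suppose that along a sequence $R\to\infty$ one has $z/R\to\tau$ with $0\le z\le\tau_*R$, $X/R\to s>0$, and $u(X+\cdot,z)\to e^{i\gamma}S_\lambda$ locally uniformly, with $|\lambda|<1$. Then $(s,\lambda)=(s_k(\tau),\lambda_k(\tau))$ for some $k$. Two such sequences of radii with the same $z$, $s$ and $\lambda$ stay a bounded distance apart.}

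\medskip
By Eq.~(\ref{shape}), the root-mean-square deviation from the predicted soliton profile is $O(R^{-1/2})$. The trajectories may pass through $\lambda_k=0$, and the radii of different rings may cross.

Theorem 1 will be deduced with the help of a statement about all fields of energy $O(R)$. Fix $a>0$, let $\zeta$ be a smooth step of fixed shape rising from $0$ to $1$ on $[aR-1,aR]$, and define on the whole line
\begin{equation}
U(x,z)=\zeta(x)u(x,z)+1-\zeta(x).
\label{cut}
\end{equation}
If $E\le MR$, then $H[U(z)]\le C(M,a)$ for all $z$ and all large $R$. For a function $F$ on $\Omega$ put
\[
\mu_U[F]=\sum_l\int F(x/R,\Lambda_l)\,|\Psi_l(x)|^2dx ,
\]
where $\Lambda_l$ and $\Psi_l$ are the eigenvalues and normalized eigenfunctions of $L_U$. The measure $\mu_U$ counts bound states by position and eigenvalue.

\medskip\noindent
\textbf{Theorem 2.} \emph{Fix $M,\tau_*>0$ and $F\in C_c^\infty(\Omega)$. Let $a$ be so small that all $F\circ\mathcal K_\tau$, $0\le\tau\le\tau_*$, are supported in $s>3a$. There is a constant $C$ such that, for large $R$, every solution with $E\le MR$ satisfies}
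\begin{equation}
\big|\mu_{U(\tau R)}[F]-\mu_{U(0)}[F\circ\mathcal K_\tau]\big|\le C(\ln R)^{-1/2},\qquad 0\le\tau\le\tau_* .
\label{transport}
\end{equation}

\section{Soliton shape vs.\ propagation distance}
\label{s3}

In this section $U$ is any field on the line with finite energy. Constants depend only on a bound for $H[U]$ and on a number $\lambda_*<1$, and we consider eigenvalues with $|\lambda|\le\lambda_*$. The symbol $\|\cdot\|$ denotes the $L^2$ norm or the operator norm.

\subsection{Bound states}

Write $\rho=|U|^2$ and $\eta=1-\rho$. On a unit interval $U$ varies by at most $H^{1/2}$, and $|\eta|\le H^{1/2}$ at some point. Hence $|U|\le C$. Moreover,
\begin{equation}
L_U^2=-\partial_x^2+\rho-i\sigma_3Q(U_x)\ \ge\ -\partial_x^2+1-V,\qquad V=|\eta|+|U_x| .
\label{square}
\end{equation}
Since $V\in L^2$, the spectrum in the gap is discrete. The Lieb--Thirring inequality \cite{LT} states that the negative eigenvalues $E_l$ of $-\partial_x^2-V$ satisfy $\sum|E_l|^{3/2}\le\frac3{16}\int V^2dx$. It follows that the number of eigenvalues of $L_U$ in $[-\lambda_*,\lambda_*]$ is at most a constant $N$.

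The eigenvalues are simple, because the Wronskian of two solutions is constant. The operator commutes with the conjugation $(\Psi_1,\Psi_2)\mapsto(\bar\Psi_2,\bar\Psi_1)$. A normalized eigenfunction can therefore be written as $\Psi=(\psi,\bar\psi)/\sqrt2$, where
\begin{equation}
\psi_x=i\lambda\psi-U\bar\psi .
\label{laxx}
\end{equation}
By uniqueness for this equation, $\psi$ has no zeros, even where $U$ vanishes. We introduce real variables by
\[
\psi=\sqrt n\,e^{i\theta/2},\quad Ue^{-i\theta}=\alpha+i\beta,\quad U_xe^{-i\theta}=A+iB,\quad b=\beta-\lambda,\quad W=\eta-A .
\]
Equivalent variables are used in Ref.~\cite{HZ} for small perturbations of one soliton. For the soliton itself, $n=(\nu/2)\,{\rm sech}^2\nu x$ and $b=B=W=0$. Equation~(\ref{laxx}) gives
\begin{equation}
n_x=-2\alpha n,\qquad\theta_x=-2b,\qquad\alpha_x=A-2b\beta,\qquad b_x=B+2\alpha b .
\label{xeq}
\end{equation}
In particular $|n_x|\le Cn$, so $n$ is bounded pointwise by a constant times its integral over an adjacent unit interval. We write $\av K=\int Kn\,dx$.

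\medskip\noindent
\textbf{Lemma 1.} \emph{Let $J$ be a primitive of the momentum density $j=\Imm(\bar UU_x)$, and let $\Theta=\theta-J$. Then $|\Theta(x)-\Theta(x')|\le C$ for all $x,x'$.}

\emph{Proof.} Where $U\neq0$, let $\phi=\arg U$ and $\vartheta=\phi-\theta$. Then
\[
\Theta_x=\eta\phi_x-\vartheta_x,\qquad \vartheta_x=\phi_x+2(\sqrt\rho\,\sin\vartheta-\lambda).
\]
Choose smooth $2\pi$-periodic functions $k_\pm\ge0$ of mean one, supported on arcs around $\pm\pi/2$ on which $\pm\sin\vartheta\ge(1+\lambda_*)/2$. Where $|\eta|<1/4$,
\[
\pm k_\pm(\vartheta)\vartheta_x\ge k_\pm(\vartheta)\big(1-\lambda_*-|\phi_x|-2|\eta|\big)\ge-Ce .
\]
Let $P_\pm$ be periodic primitives of $1-k_\pm$. Let $\chi(\eta)$ be a smooth cutoff equal to one for $|\eta|\le1/4$ and to zero for $|\eta|\ge1/2$. Then
\[
\pm\,\partial_x\big[\Theta+\chi(\eta)P_\pm(\vartheta)\big]\le Ce .
\]
For $|\eta|<1/4$ this follows from the preceding formulas. Elsewhere $e\ge1/16$, and the left side is at most $C(1+|U_x|)\le Ce$. Integrating both inequalities proves the lemma. $\square$

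\medskip
We also need a localization bound. Suppose that $\lambda$ is at distance at least $\delta$ from the rest of the spectrum. For a bounded real Lipschitz function $w$, the vector $(w-\av w)\Psi$ is orthogonal to $\Psi$, and $L_U-\lambda$ maps it to $-i\sigma_3w_x\Psi$. Its norm is thus at most $\|w_x\|_\infty/\delta$. Taking for $w$ truncations of $x$, we obtain
\begin{equation}
\av{(x-\av x)^2}\le\delta^{-2}.
\label{var}
\end{equation}

\subsection{An exact identity for planar propagation}

If $H[U(0)]<\infty$ and $U_{xx}(0)\in L^2$, Eq.~(\ref{planar}) has a global solution which conserves $H$, with $U_z$ and $U_{xx}$ continuous in $L^2$ \cite{Zhidkov}. Simple isolated eigenvalues and their eigenfunctions are then continuously differentiable in $z$. They satisfy $\lambda_z=0$ and
\begin{equation}
\psi_z=i(\eta-2\lambda^2)\psi+(2\lambda U-iU_x)\bar\psi .
\label{laxz}
\end{equation}
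Indeed, let $\xi\in H^1$ be the right side and $\Xi=(\xi,\bar\xi)/\sqrt2$. The compatibility of the Lax pair (\ref{laxx}), (\ref{laxz}) means that $(L_U-\lambda)\Xi=-Q(U_z)\Psi$. Also $(\Psi,\Xi)=\av{2\lambda\alpha+B}=0$ by Eq.~(\ref{xeq}). These two conditions force $\lambda_z=0$ and $\Psi_z=\Xi$.

The momentum balance is $j_z+\Pi_x=0$, with $\Pi=2|U_x|^2+\rho^2-1-\frac12\rho_{xx}$. We may therefore choose $J$ so that $J_z=-\Pi$.

\medskip\noindent
\textbf{Lemma 2.} \emph{For every such solution and every eigenvalue,}
\begin{equation}
\frac{d}{dz}\av{\Theta+\alpha b}=\av D,\qquad
D=(W+b^2)^2+b^4+B^2+2(B+\alpha b)^2+2\nu^2b^2 .
\label{identity}
\end{equation}
\emph{Consequently $\int_0^\infty\av D\,dz\le C$.}

\medskip
Note that $W^2+B^2+b^2\le CD$, so $D$ measures the local departure from a soliton. The quantity $\av\Theta$ is essentially the momentum on one side of the bound state. Almost monotone localized momenta are a standard tool near a soliton \cite{BGS}. Here the weight is supplied by the eigenfunction, and the correction $\alpha b$ makes the monotonicity exact for fields of any size.

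\emph{Proof.} Put $\DD=\partial_z+2\lambda\partial_x$. Equations~(\ref{xeq}) and (\ref{laxz}) give
\[
\DD n=2nB=2(nb)_x,\qquad\DD\theta=2W,\qquad\DD\alpha=-B_x,\qquad\DD b=-W_x .
\]
Integration by parts yields the two rules
\begin{equation}
\frac d{dz}\av K=\av{\DD K-2bK_x},\qquad\av{K_x}=2\av{\alpha K}.
\label{rules}
\end{equation}
We have $j=\alpha B-\beta A$, $\rho_x=2(\alpha A+\beta B)$, $\Theta_x=-2b-j$, and
\[
\DD\Theta=2A^2+2B^2+\eta^2-2A-2\lambda j-\tfrac12\rho_{xx}.
\]
Since $\av{\rho_{xx}}=2\av{\alpha\rho_x}$, it follows that
\begin{equation}
\frac d{dz}\av\Theta=\big\langle2A^2+2B^2+\eta^2+4b^2-2A(\nu^2+\alpha^2+b^2)-4\lambda\alpha B\big\rangle .
\label{first}
\end{equation}
Next, $-\av{bB_x}=\av{B^2}$ and $-\av{\alpha W_x}=\av{(\alpha_x-2\alpha^2)W}$. Hence
\begin{equation}
\frac d{dz}\av{\alpha b}=\big\langle B^2+(A-2b\beta-2\alpha^2)W-2b^2A-2\alpha bB+4b^3\beta-4\alpha^2b^2\big\rangle .
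\label{second}
\end{equation}
Add the integrands of Eqs.~(\ref{first}) and (\ref{second}), subtract $D$, and insert $W=\eta-A$ and $\eta=\nu^2-\alpha^2-2\lambda b-b^2$. The result is
\[
(\nu^2-3\alpha^2-4\lambda b-3b^2)A-\alpha(4\lambda+6b)B
+2\alpha^2(\alpha^2-\nu^2+3\lambda b)-2b\beta(\nu^2-4\lambda b-3b^2).
\]
By Eq.~(\ref{xeq}) this equals $\Gamma_x-2\alpha\Gamma$, where
\[
\Gamma=\alpha(\nu^2-\alpha^2-4\lambda b-3b^2).
\]
Its average vanishes by Eq.~(\ref{rules}), which proves Eq.~(\ref{identity}).

It remains to bound $\Theta$ uniformly in $z$. Fix $z$ and let $x\to+\infty$. Since $\DD\theta=2W$ and $W$ is continuous in $z$ with values in $H^1$, we have $\theta(x+2\lambda z,z)-\theta(x,0)\to0$. The same holds for $J$, because $J(\cdot,z)-J(\cdot,0)\in H^1$ and $j(x,0)\to0$. With the normalization $\Theta(0,0)=0$, Lemma 1 applied at $0$ and at $z$ now gives $|\Theta(x,z)|\le C$ everywhere. Thus $\av{\Theta+\alpha b}$ is bounded, and so is the integral of $\av D$. $\square$

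\section{RDSW transverse velocity vs.\ curvature}
\label{s4}

Lemma 2 does not apply directly to the radial field. Curvature can bring eigenvalues arbitrarily close together, and then the individual eigenfunctions are unstable under perturbations. We therefore first work with traces. For a product $F=\varphi(s)h(\lambda)$ of smooth compactly supported functions,
\[
\mu_U[F]=\tr[\varphi_R\,h(L_U)],\qquad\varphi_R(x)=\varphi(x/R).
\]
Constants may now also depend on the supports and on finitely many derivatives of $\varphi$ and $h$.

\subsection{Locality and the balance equation}

\noindent
\textbf{Lemma 3.} \emph{Let $U$ and $U'$ have bounded planar energy. Let $\mathcal B(x)$ be a bounded matrix function supported in a set $\Sigma$, and let $\ell\ge1$. Then}
\begin{equation}
\big|\tr\mathcal B[h(L_U)-h(L_{U'})]\big|\le C\|\mathcal B\|_\infty\Big(\sup_{{\rm dist}(x,\Sigma)\le\ell}|U-U'|+\ell^{-2}\Big).
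\label{local}
\end{equation}

\emph{Proof.} The operator under the trace has rank at most $2N$, so it suffices to bound its norm. We use the Helffer--Sj\"ostrand formula \cite{Davies},
\[
h(L)=\frac1\pi\int\bar\partial\tilde h(w)\,G\,d^2w,\qquad G=(L-w)^{-1},
\]
where $\tilde h$ is a compactly supported extension of $h$ with $|\bar\partial\tilde h|\le C|\Imm w|^4$.

Let $\chi_0$ and $\chi_1$ be the indicators of $\Sigma$ and of the set ${\rm dist}(x,\Sigma)>\ell$. Choose cutoffs $\omega_1,\omega_2$ with slopes $O(1/\ell)$ such that $\omega_1=1$ on $\Sigma$, $\omega_2=1$ on the support of $\omega_1$, and $\omega_2\chi_1=0$. We have $[\omega,G]=G[L,\omega]G$ and $[L,\omega]=-i\sigma_3\omega_x$. Therefore
\begin{equation}
\|\chi_0G\chi_1\|=\|\chi_0G[L,\omega_1]G[L,\omega_2]G\chi_1\|\le C\ell^{-2}|\Imm w|^{-3}.
\label{far}
\end{equation}
In the resolvent identity $G_U-G_{U'}=G_UQ(U'-U)G_{U'}$, split $Q$ into $(1-\chi_1)Q$ and $\chi_1Q$. The two parts give the two terms of Eq.~(\ref{local}). $\square$

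\medskip
Now let $U$ be the field (\ref{cut}), and let $\varphi$ be supported in $s>3a$. This field solves Eq.~(\ref{planar}) with an additional term $g=g_0+g_1$ on the right. Here $g_1=i\zeta u_x/x$ has norm $O(1/R)$, while $g_0$ has norm $O(1)$ and is supported in $[aR-1,aR]$. The derivative of $\mu_U[F]$ is linear in $U_z$, so we treat the three parts of $U_z$ separately.

i) The planar part leaves the eigenvalues fixed and transports $n$ with the velocity $2\lambda-2b$. It contributes $\sum_lh(\Lambda_l)\av{2(\Lambda_l-b)\partial_x\varphi_R}_l$. The index $l$ means that all variables refer to $\Psi_l$.

ii) A variation $g\in L^2$ of $U$ changes $h(L)$ at the rate $h_g=-\pi^{-1}\int\bar\partial\tilde h\,GQ(g)G\,d^2w$. This operator has rank at most $2N$. Since $G$ maps $L^2$ to $H^1\subset L^\infty$, we have $\|Q(g)G\|\le C\|g\|/|\Imm w|$. By Eq.~(\ref{far}) with $\ell=aR$, the contribution $\tr(\varphi_Rh_{g_0})$ is $O(R^{-2})$.

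iii) Commuting $\varphi_R$ with the first resolvent gives $\|\varphi_Rh_{g_1}-h_{\varphi_Rg_1}\|\le C\|g_1\|/R=O(R^{-2})$. First-order perturbation theory for the eigenvalues gives $\tr h_{\varphi_Rg_1}=\sum_lh'(\Lambda_l)\av{\varphi_RA/x}_l$.

From Eq.~(\ref{xeq}) and $A=1-\rho-W$ we obtain the pointwise relations
\begin{align}
nA&=(n\alpha)_x+2n(\rho-\lambda\beta),\label{A1}\\
3n(\rho-\lambda\beta)&=n\nu^2-(n\alpha)_x-n(W+\lambda b).\label{A2}
\end{align}
The integral of $(n\alpha)_x$ against $\varphi_R/x$ is $O(R^{-2})$. Using Eq.~(\ref{A1}), we arrive at the balance equation
\begin{equation}
R\frac d{dz}\mu_U[F]=T_U[F]+O(R^{-1}),
\label{balance}
\end{equation}
where, with $s=x/R$,
\[
T_U[F]=2\sum_l\Big\langle h(\Lambda_l)\varphi'(s)(2\Lambda_l-\beta)+h'(\Lambda_l)\frac{\varphi(s)}{s}(\rho-\Lambda_l\beta)\Big\rangle_l .
\]
Because $n\beta=\Psi^\dagger Q(U)\Psi$, the quantity $T_U[F]$ is a finite sum of traces of the type in Lemma 3. The multipliers are bounded, supported where $\varphi_R$ is, and polynomial in $U(x)$ and $\bar U(x)$. Finally, Eq.~(\ref{A2}) shows that for every field $U'$ of bounded planar energy
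\begin{equation}
\big|T_{U'}[F]-\mu_{U'}[\mathcal XF]\big|\le C\Big(R^{-1}+\sum_{\Lambda_l\in\,{\rm supp}\,h}\av D_l^{1/2}\Big).
\label{closure}
\end{equation}

\subsection{Transport of the spectrum}

We prove Theorem 2. Divide the $z$ axis into intervals of length $Z=c\ln R$. On each interval let $\tilde U$ be the solution of Eq.~(\ref{planar}) that equals $U$ at the left end, and put $v=U-\tilde U$. Let $\omega$ rise from $0$ to $1$ on $[aR,2aR]$ with slope $O(1/R)$. Both fields have bounded planar energy, and $\omega g_0=0$. The equation for $v$ therefore gives
\[
\frac d{dz}\|\omega v\|^2\le C\|\omega v\|\big(\|\omega v\|+\|\omega_x\|_\infty\|v_x\|+\|g_1\|\big)\le C\|\omega v\|\big(\|\omega v\|+R^{-1}\big).
\]
For small $c$ this implies $\|\omega v\|\le CR^{-1/2}$. Interpolation with the bound on $\|v_x\|$ gives $|v|\le CR^{-1/4}$ for $x\ge2aR$.

By Lemma 3, replacing $U$ by $\tilde U$ changes $T_U[F]$ and $\mu_U[\mathcal XF]$ by $O(R^{-1/4})$. For $\tilde U$, Lemma 2 and the Cauchy--Schwarz inequality show that the mean of $\av D_l^{1/2}$ over the interval is $O(Z^{-1/2})$. This bound does not involve the distances between the eigenvalues. Equations~(\ref{balance}) and (\ref{closure}) now give
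\begin{equation}
\int_0^{\tau_*}\Big|\frac d{d\tau}\mu_{U(\tau R)}[F]-\mu_{U(\tau R)}[\mathcal XF]\Big|\,d\tau\le C(\ln R)^{-1/2}.
\label{weak}
\end{equation}

Consider next a smooth $\tau$-dependent function supported in a fixed compact subset of $\Omega\cap\{s>3a\}$. Expanding it in a Fourier series in $(s,\lambda)$ and multiplying by fixed cutoffs, we write it as a sum of products. The coefficients decay faster than any power, uniformly in $\tau$, while the constants in Eq.~(\ref{weak}) grow polynomially. Hence Eq.~(\ref{weak}) holds for such functions, with $\partial_\tau+\mathcal X$ in place of $\mathcal X$. The function $F\circ\mathcal K_{\tau_1-\tau}$ is annihilated by this operator. Integration over $0\le\tau\le\tau_1$ proves Eq.~(\ref{transport}). $\square$

\medskip
For a ring-shaped input, Lemma 3 and Eq.~(\ref{input}) allow us to replace $U(0)$ by $f(\cdot-R)$. Together with Eq.~(\ref{var}), this gives
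\begin{equation}
\mu_{U(0)}[F]=\sum_kF(1,\lambda_k^0)+O(R^{-1/2}).
\label{start}
\end{equation}
Theorem 2 then shows that, uniformly for $0\le\tau\le\tau_*$,
\begin{equation}
\mu_{U(\tau R)}[F]\longrightarrow\sum_kF(s_k(\tau),\lambda_k(\tau))\qquad(R\to\infty).
\label{limit}
\end{equation}
At each $\tau$ the points on the right are distinct, because the eigenvalues of $L_f$ are simple and $\mathcal K_\tau$ is one-to-one. Only finitely many trajectories meet a compact subset of $\Omega$, because $s\nu^3$ is conserved.

\subsection{Evolution of an individual ring}

We now prove Theorem 1. Equation~(\ref{limit}) shows that each ring is spectrally isolated in its own neighbourhood. This allows us to use the identity (\ref{identity}) over distances of order $R$ instead of $\ln R$.

Fix $k$ and write $p(\tau)=(s_k(\tau),\lambda_k(\tau))$. Choose $\delta>0$ such that, for all $\tau\in[0,\tau_*]$, the closed square of half-side $5\delta$ around $p(\tau)$ lies in $\Omega$ and contains no other point of Eq.~(\ref{limit}). Take $a$ small enough for test functions supported in these squares. Divide $[0,\tau_*]$ into finitely many segments on which $p$ moves by less than $\delta/4$. In Steps 1--3 we work on one segment, on which $p$ starts at $(s_\circ,\lambda_\circ)$.

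\emph{Step 1: a window with quiet edges.} Let $\epsilon>0$ be small and $\ell_0\ge1$ large. Both will be fixed in Step 2, independently of $R$. By averaging over positions, we can choose radii $a_\pm$ with $2\delta\le\pm(a_\pm/R-s_\circ)\le3\delta$ such that
\begin{equation}
\int_{-1}^{\tau_*R+1}q(z)\,dz\le C,\qquad q(z)=\sum_\pm\int_{|x-a_\pm|\le\ell_0}e\,dx .
\label{quiet}
\end{equation}
Call $z$ quiet if, on each of the two intervals $|x-a_\pm|\le\ell_0$, the field is uniformly within $\epsilon$ of a constant of modulus one.

On these intervals $u$ is bounded in $H^1$ and $u_z$ in $H^{-1}$. By interpolation, $|u(x,z)-u(x,z')|\le C|z-z'|^{1/4}$. If $z$ is not quiet, $q$ is therefore bounded below on a neighbourhood of $z$ of fixed length. By Eq.~(\ref{quiet}), all such $z$ are covered by a bounded number of unit intervals. We call the remaining values of $z$ regular. They form a bounded number of intervals.

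For regular $z$, let $m_\pm(z)$ be a smooth weighted average of $u$ over the unit interval just outside $a_\pm$, divided by its modulus. Let $\zeta^\flat$ be a smooth cutoff which equals one on $[a_-,a_+]$ and falls to zero across these unit intervals. Define
\[
U^\flat=\zeta^\flat u+(1-\zeta^\flat)m_\pm ,
\]
with $m_-$ on the left and $m_+$ on the right. Its planar energy is bounded independently of $R$, $\epsilon$ and $\ell_0$.

\emph{Step 2: the window contains one isolated eigenvalue near $\lambda_\circ$.} Let $h\ge0$ be supported in $|\lambda-\lambda_\circ|<3\delta$. Split $\tr h(L_{U^\flat})$ by means of the indicators of $[a_-,a_+]$ and of the two outer half-lines. Apply Lemma 3 with $\ell=\ell_0$, comparing $U^\flat$ with $U$ on the interval and with $m_\pm$ on the half-lines. A constant field of modulus one has no spectrum in the gap. The indicator of $[a_-,a_+]$ lies between two smooth cutoffs for which Eq.~(\ref{limit}) has the same limit. Thus
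\[
\tr h(L_{U^\flat})=h(\lambda_k(\tau))+O(\epsilon+\ell_0^{-2})+o(1).
\]
We use two such functions. The first equals one for $|\lambda-\lambda_\circ|\le2\delta$. The second equals one for $|\lambda-\lambda_\circ|\le\delta/4$ and is supported in $|\lambda-\lambda_\circ|<\delta/2$. Fix $\epsilon$ and $\ell_0$ so that both errors are below $1/2$ for large $R$.

Then $L_{U^\flat}$ has exactly one eigenvalue $\Lambda$ within $2\delta$ of $\lambda_\circ$, and $|\Lambda-\lambda_\circ|<\delta/2$. From now on, $\psi$ and $\av\cdot$ refer to this eigenvalue. Equation~(\ref{var}) applies to it. Put $Y=\av x$. By Lemma 3, for product functions $F$ supported within $7\delta/4$ of $(s_\circ,\lambda_\circ)$ in each coordinate,
\begin{equation}
\mu_U[F]=\mu_{U^\flat}[F]+O(R^{-2})=F(Y/R,\Lambda)+O(R^{-1}).
\label{point}
\end{equation}
Take $F$ equal to one within $\delta/4$ of this point and supported within $\delta/2$. Comparison with Eq.~(\ref{limit}) shows that $|Y/R-s_\circ|<\delta/2$.

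\emph{Step 3: the defect is integrable.} The field $U^\flat$ solves Eq.~(\ref{planar}) with an additional term
\[
g=\frac{i\zeta^\flat u_x}{x}+(1-\zeta^\flat)\frac{dm_\pm}{dz}-2i\zeta^\flat_xu_x-i\zeta^\flat_{xx}(u-m_\pm)+2i\big[\zeta^\flat(1-|u|^2)u-(1-|U^\flat|^2)U^\flat\big].
\]
On $[a_-,a_+]$ its norm is $O(1/R)$. Equation~(\ref{nls}) gives $|dm_\pm/dz|\le Cq^{1/2}$. On the two transition intervals $|u-m_\pm|\le Cq^{1/2}$, so $g$ and $U^\flat_x$ have norms $O(q^{1/2})$ there. Farther out $U^\flat_x=0$. By Eq.~(\ref{var}), $\psi$ is $O(1/R)$ outside $[a_-,a_+]$, both in $L^2$ and pointwise. Since $q\le C$, we conclude that
\begin{equation}
\|g\psi\|\le CR^{-1},\qquad\int|g|\,|U_x^\flat|\,dx\le C(R^{-1}+q).
\label{force}
\end{equation}

For $x>a_++1$ the eigenfunction is a pure exponential, with $\alpha+i\beta=\sqrt{1-\Lambda^2}+i\Lambda$. We normalize $J=\arg m_+$ there and choose the branches so that $\Theta=-\arcsin\Lambda$. Lemma 1 then gives $|\Theta|\le C$ everywhere. Integrating the momentum balance from $+\infty$, we find
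\[
J_z=-\Pi+J_g,\qquad J_g=\Imm(\bar U^\flat g)-2\int_x^\infty\Imm(\bar gU_x^\flat)\,dx' .
\]
By Eq.~(\ref{force}), $\av{|J_g|}\le C(R^{-1}+q)$. First-order perturbation theory gives $|\Lambda_z|\le\|g\psi\|$. It also shows that $\psi_z$ differs from the right side of Eq.~(\ref{laxz}) by a function $\psi_g$ with $\|\psi_g\|\le\|g\psi\|/\delta$.

The derivative of $\av{\Theta+\alpha b}$ is linear in $U^\flat_z$, $\psi_z$, $\Lambda_z$ and $J_z$. Their planar parts contribute $\av D$, by Lemma 2. The function $\psi_g$ changes $n_z$ and $n\theta_z$ by at most $2|\psi||\psi_g|$, and $\Theta$, $\alpha$, $b$ are bounded. The remaining contribution is therefore at most $C(\|\psi_g\|+\|g\psi\|+\av{|J_g|})$. Hence
\[
\frac d{dz}\av{\Theta+\alpha b}=\av D+O(R^{-1}+q).
\]
We integrate over the bounded number of regular intervals, use Eq.~(\ref{quiet}), and sum over the segments. This gives
\begin{equation}
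\int_{\rm regular}\av D\,dz\le C .
\label{defect}
\end{equation}

\emph{Step 4: the trajectory.} Let $\chi$ be smooth, equal to one on $[-\delta,\delta]$, and supported in $(-3\delta/2,3\delta/2)$. For all $z\in[0,\tau_*R]$ define the vector
\[
\hat p(\tau)=\mu_{U(z)}[\mathbf F],\qquad\mathbf F=(s,\lambda)\,\chi(s-s_k(\tau))\,\chi(\lambda-\lambda_k(\tau)).
\]
By Eq.~(\ref{balance}), $d\hat p/d\tau$ is bounded. By Eq.~(\ref{start}), $\hat p(0)=p(0)+O(R^{-1/2})$.

For regular $z$ we have $\mathbf F=(s,\lambda)$ near the point $(Y/R,\Lambda)$. Equation~(\ref{point}) gives $\hat p=(Y/R,\Lambda)+O(R^{-1})$ and $\mu_U[\partial_\tau\mathbf F]=O(R^{-1})$. By Lemma 3 we may replace $U$ by $U^\flat$ in $T_U[\mathbf F]$, with an error $O(R^{-2})$. Equations~(\ref{balance}) and (\ref{closure}) then show that $\hat p$ solves the system (\ref{KY}) with a residual $O(R^{-1}+\av D^{1/2})$.

By Eq.~(\ref{defect}) and the Cauchy--Schwarz inequality, the integral of this residual over $\tau$ is $O(R^{-1/2})$. The nonregular values of $\tau$ have measure $O(R^{-1})$. Gronwall's inequality gives $|\hat p-p|\le CR^{-1/2}$. Thus, for regular $z$,
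\begin{equation}
|Y-Rs_k(\tau)|\le CR^{1/2},\qquad|\Lambda-\lambda_k(\tau)|\le CR^{-1/2}.
\label{params}
\end{equation}

\emph{Step 5: the profile.} For regular $z$, let $X_k$ be the leftmost point at which $n$ is maximal. Equation~(\ref{square}) gives $1-\Lambda^2\le\av V\le\|V\|(\max n)^{1/2}$, so $n(X_k)$ is bounded below. Since $|n_x|\le Cn$, it is bounded below on $|x-X_k|\le\ell$ as well. By Eq.~(\ref{var}), $|X_k-Y|\le C$, and in particular $U^\flat=u$ on this interval.

On the same interval $W$, $b$ and $b_x=B+2\alpha b$ have $L^2$ norms $O(\av D^{1/2})$. Hence $b$ and $\theta-\theta(X_k)$ are $O(\av D^{1/2})$ pointwise. Moreover,
\[
\alpha_x=1-\Lambda^2-\alpha^2-W+O(|b|),\qquad\alpha(X_k)=0,
\]
where the initial condition follows from $n_x(X_k)=0$. Without the last two terms the solution is the real part of $S_\Lambda(x-X_k)$. Gronwall's inequality therefore gives, with $\gamma_k=\theta(X_k)$,
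\[
\max_{|y|\le\ell}\big|u(X_k+y,z)-e^{i\gamma_k}S_\Lambda(y)\big|\le C\av D^{1/2}.
\]
For the nonregular $z$, which have bounded total length, put $X_k=Rs_k$ and $\gamma_k=0$. Equations~(\ref{defect}) and (\ref{params}) now prove part i).

\emph{Step 6: no other rings.} Take a sequence as in part ii). Center the eigenfunction of $e^{i\gamma}S_\lambda$ at $X$, and cut it off at a distance that grows sufficiently slowly with $R$. This gives unit vectors $\Psi_R$ with $\|(L_U-\lambda)\Psi_R\|\to0$. If $\varphi,h\ge0$ are equal to one near $s$ and $\lambda$, respectively, then
\[
\mu_U[\varphi h]=\tr\big[\varphi_R^{1/2}h(L_U)\varphi_R^{1/2}\big]\ge(\Psi_R,h(L_U)\Psi_R)\to1 .
\]
The supports can be arbitrarily small, so $(s,\lambda)$ is one of the points in Eq.~(\ref{limit}). Two sequences at unbounded distance would give, along a subsequence, two such vectors with disjoint supports. The limit would then be at least two, whereas each point in Eq.~(\ref{limit}) has weight one. This completes the proof of Theorem 1. $\square$

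\section{RDSW transverse dynamics vs.\ initial phase shift}
\label{s5}

Theorem 1 reduces the propagation problem to the spectrum of the input profile. The solution of Eq.~(\ref{KY}) is known \cite{KY,KK}. In terms of $t=\lambda/\nu$, the trajectory starting at $(1,\lambda^0)$ is
\begin{equation}
s=s_{\min}(1+t^2)^{3/2},\qquad\tau=\tau_{\min}+\tfrac12s_{\min}(3t+t^3),
\label{orbit}
\end{equation}
where
\[
s_{\min}=[1-(\lambda^0)^2]^{3/2},\qquad\tau_{\min}=-\tfrac12\lambda^0[3-2(\lambda^0)^2].
\]
A ring with $\lambda^0\ge0$ expands from the start. A ring with $\lambda^0<0$ contracts to $R_{\min}=s_{\min}R$, is black at $z=\tau_{\min}R$, and expands afterwards. These statements, and those below, hold with the accuracy of Theorem 1.

\subsection{Phase masks}

Let $f=e^{i\Phi(x)}$, where $\Phi$ is smooth, monotonic, and constant on each side of an interval of width $w$. As in Ref.~\cite{exp}, put $\Delta\Phi=\Phi_{in}-\Phi_{out}$. For $0<|\Delta\Phi|\le\pi$ we have the following.

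i) At least one ring is generated, however small the step.

ii) If $\Delta\Phi>0$, all rings expand from the start.

iii) If $\Delta\Phi<0$, all rings first contract, and each has
\begin{equation}
R_{\min}<R\sin^3(|\Delta\Phi|/2).
\label{rmin}
\end{equation}

iv) For small $w$ there is exactly one ring, with $|\lambda^0|=\cos(\Delta\Phi/2)+O(w)$. The bound (\ref{rmin}) is therefore sharp.

To prove this we use the pendulum form of the ZS problem, due to Wu, Liu and Niu \cite{WLN}. The eigenvalue of an abrupt step is classical \cite{GK}. Complex conjugation reverses the signs of both $\Delta\Phi$ and $\lambda$, so we may assume $\Phi_x\le0$. Put $\lambda=\cos\kappa$ with $0<\kappa<\pi$, and $y=\pi/2-\Phi+\theta$. Then $\alpha=\sin y$, and
\[
y_x=|\Phi_x|+2(\cos\kappa-\cos y).
\]
The solution that decays on the left has $y=-\kappa$ before the step. It is an eigenfunction exactly when its value $y_+$ at the end of the step lies in $\kappa+2\pi\mathbb Z$.

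By comparison with the constant $-\kappa$, we have $y\ge-\kappa$. An eigenfunction must therefore cross the interval $(-\kappa,\kappa)$, on which $y_x<|\Phi_x|$. This requires $2\kappa<\Delta\Phi$, which proves ii) and iii). The continuous function $y_+-\kappa$ is at least $\Delta\Phi$ at $\kappa=0$, and by the crossing argument it is negative at $\kappa=\Delta\Phi/2$. This proves i). Finally, $y_+-\kappa=\Delta\Phi-2\kappa+O(w)$, and its derivative in $\kappa$ is $-2+O(w)$. This proves iv).

Statements ii) and iii) are the sign rule seen in the two diffraction orders in Ref.~\cite{exp}. For the shift $|\Delta\Phi|=2\pi/3$ used there, the limit of a narrow step gives one ring of initial contrast $3/4$. In the contracting order it turns at
\[
R_{\min}=\frac{3\sqrt3}{8}R\approx0.65R,\qquad z=\frac58R .
\]
Here $R\to\infty$ is taken before $w\to0$.

\subsection{Amplitude masks and odd inputs}

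For an annular amplitude mask, let $f$ be smooth with $0\le f\le1$, equal to one outside a bounded interval, and not identically one. As in the planar theory \cite{GK}, the eigenvalues come in pairs $\pm\lambda^0$ and there is no threshold. The symmetry follows by conjugation. Zero is not an eigenvalue, since at $\lambda=0$ the real and imaginary parts of $\psi$ are multiples of $\exp(\mp\int f\,dx)$. At least one pair exists, because $L_f^2-1$ decouples into the operators $-\partial_x^2+f^2-1\pm f_x$, whose potentials have negative integral. By Theorem 1, such a dark annulus always splits into pairs of coaxial rings. One ring of each pair expands, and the other first contracts.

Finally, let $f$ be any odd profile, possibly complex. This includes a $\pi$ jump distorted by diffraction across the ring, since free planar propagation preserves parity. Because zero is not in the essential spectrum, Eq.~(\ref{laxx}) with $\lambda=0$ has a nonzero solution that is square integrable at $+\infty$. The function $\psi(-x)$ solves the same equation with the same value at $x=0$. Thus $\psi$ is even, and zero is an eigenvalue. Every odd input therefore generates a ring with $\lambda^0=0$, which follows the trajectory of an ideal black ring. The same reflection shows that any further rings come in pairs $\pm\lambda^0$.

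\section{Conclusion}

In a Kerr medium the Kivshar--Yang law needs no preparation of the input. A ring-shaped beam of any profile and large radius $R$ generates one RDSW for each ZS eigenvalue of the profile, and no other soliton rings of comparable radius. Each follows the law with a relative error $O(R^{-1/2})$ over distances of order $R$. The proof uses no information about the field near the axis beyond energy conservation. For monotonic phase masks it gives the direction of motion and a sharp bound on the minimum radius.

The results assume exact radial symmetry, so they do not address the azimuthal instability \cite{Theo}. They do not describe the radiation between the rings. The identity (\ref{identity}) uses the Lax pair of the cubic equation, and saturable or nonlocal media are not covered. The numbers in Sec.~\ref{s5} are therefore predictions for large rings in a Kerr medium, and not a fit to the small rings in the saturable liquid of Ref.~\cite{exp}.

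\end{document}
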